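# Optimal Distributed Edge Coloring at the Greedy Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sequential greedy algorithm colors the edges of a graph of maximum degree $\Delta$ with $2\Delta-1$ colors. In the LOCAL model, the only known lower bound for this problem is Linial's $\Omega(\log^* n)$. The fastest deterministic algorithms take $O(\log^{12}\Delta+\log^* n)$ and $\widetilde O(\log^{5/3}n)$ rounds.

We close this gap with a deterministic algorithm that runs in $O(\log^* n)$ rounds on all graphs, with no dependence on $\Delta$.

Combined with the reductions of Jakob, Maus and Schager, this gives $(2\Delta-2)$-edge coloring in $O(\log n)$ deterministic and $O(\log\log n)$ randomized rounds on all graphs with $\Delta\ge3$. All of these bounds are optimal as functions of $n$.

## 1 Introduction

A proper edge coloring gives different colors to adjacent edges. With $2\Delta-1$ colors, every partial coloring can be completed, and with fewer colors this fails. The difference is visible in the LOCAL model, where the $n$ vertices have unique $O(\log n)$-bit identifiers and exchange messages of unbounded size in synchronous rounds. On bounded-degree graphs, $2\Delta-1$ colors take $\Theta(\log^* n)$ rounds [Lin92], whereas $2\Delta-2$ colors require $\Omega(\log n)$ deterministic and $\Omega(\log\log n)$ randomized rounds [CHL+18].

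Jakob, Maus and Schager [JMS25] reduced the second problem to the first with an overhead that matches these lower bounds. On general graphs, what remains is therefore the complexity of $(2\Delta-1)$-edge coloring itself. This is one of the four classical symmetry-breaking problems. The other three, maximal independent set, maximal matching and $(\Delta+1)$-vertex coloring, are all known to become harder as $\Delta$ grows [BBH+21, BBd+26]. We show that edge coloring does not.

### 1.1 Our contributions

**Theorem 1.** *There is a deterministic LOCAL algorithm that computes a $(2\Delta-1)$-edge coloring of any simple $n$-vertex graph of maximum degree $\Delta$ in $O(\log^* n)$ rounds. The hidden constant does not depend on $\Delta$.*

This is optimal even for randomized algorithms, already on cycles [Lin92, Nao91]. Inserting it into the reductions of [JMS25] settles the other side of the threshold.

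**Corollary 2.** *For every $\Delta\ge3$, a $(2\Delta-2)$-edge coloring can be computed in $O(\log n)$ deterministic rounds, and with high probability in $O(\log\log n)$ randomized rounds.*

Our algorithm uses large messages and exhaustive local search, and its constants are enormous. It also needs a common palette, so it does not solve list edge coloring.

### 1.2 Our technique in a nutshell

We direct each uncolored edge from a *tail* to a *head*. Tails have many uncolored edges, and heads have at most $b\ll\Delta$ incoming ones. Two constant-round steps increase $\Delta/b$ exponentially, which leads to $O(\log^*\Delta)$ steps in total.

**Cut and choose.** To imitate a random choice on an edge, the tail cuts the possible outcomes into groups and the head chooses a group. This shrinks $M$ outcomes to $\ln^2M$ and is nearly harmless for both sides. With it, a tail can color all but a few of its edges.

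**Demands.** The remaining edges are the difficulty, as there may be no color to spare. Each edge receives a random-looking menu of color sets. The tail *demands* one set, and the head answers with a color from it.

The menus are so sparse that the head can answer with distinct colors, whatever is demanded. They also contain sets of all sizes, which lets the tail force as many distinct answers as it needs. This replaces a logarithmic number of halving steps by a single exchange.

**Fallback colors.** Most answers are duplicates at the tail, so edges also need fallback colors. The head picks these only after it has seen the demands, and keeps them away from its answers. Hall's theorem then completes the coloring at the tail.

### 1.3 Related work

**Greedy distributed edge coloring.** Panconesi and Rizzi [PR01] gave an $O(\Delta+\log^* n)$-round algorithm. Fischer, Ghaffari and Kuhn [FGK17] gave the first deterministic algorithm polylogarithmic in $n$. The best previous bounds are $O(\log^{12}\Delta+\log^* n)$ [BBKO22], and $\widetilde O(\log^{5/3}n)$ deterministic and $\widetilde O(\log^{5/3}\log n)$ randomized [GG24]. Randomized $O(\log^* n)$-round algorithms were known when $\Delta$ is at least polylogarithmic in $n$ [EPS15].

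In contrast, $O(\Delta)$-vertex coloring needs $\Omega(\sqrt{\log n/\log\log n})$ deterministic rounds [BBd+26], and maximal matching has deterministic complexity $\widetilde\Theta(\log n)$ [BBH+21, BLS26].

**Non-greedy distributed edge coloring.** For $2\Delta-2$ colors, [JMS25] obtained $O(\log n)$ rounds only when $\Delta=2^{O(\log^{1/12}n)}$. We refer to that paper for algorithms with smaller palettes.

**Techniques.** Completing a star by Hall's theorem is the starting point of [JMS25]. Precomputed pseudorandom tables go back to [Lin92] and also appear in [BLS26]. Our menus are multiscale relatives of Talagrand's random monotone formulas [Tal96]. The fallback colors follow the absorption method [RRS06], and Lemma 20 is an application of standard lossless expanders.

### 1.4 Organization of the paper

Section 2 fixes the parameters. Section 3 develops cut and choose and the tools built on it. Section 4 presents the algorithm. Appendix A collects the remaining subroutines.

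## 2 Preliminaries

Let $\mathcal P=[2\Delta-1]$ and $P=|\mathcal P|$. The set of colors currently free at a vertex $w$ is $F(w)$. Nodes know $n$ and $\Delta$. Randomness appears only in existence proofs, and nodes find the objects in question by exhaustive search. We omit harmless roundings.

**Definition 3 (Setting).** A *setting* has a degree bound $b\ge1$ such that $\rho=\Delta/b$ exceeds a sufficiently large constant. Put $\lambda=\rho^{1/3000}$. There are two kinds of settings.

- A *coarse* setting has a precision $\varepsilon\ge\max(e^{-\sqrt\lambda},\Delta^{-1/100})$, an integer $\sigma$ with $\sqrt\varepsilon\,\Delta\le\sigma\le b$, and a set $\Psi$ of at most $\sigma/100$ reserved colors. Put $\omega=\varepsilon\Delta$ and $\xi=\sigma/10$.
- An *exact* setting has $\lambda\ge\ln^2\Delta$. Put $\sigma=b/\lambda$, $\varepsilon=\omega=0$, $\Psi=\emptyset$ and $\xi=1/2$.

Here $\sigma$ will be the next degree bound and $\omega$ is the permitted error. In an exact setting, every $O(\omega)$ term is zero. The notation $o(\cdot)$ refers to $\rho\to\infty$.

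**Definition 4 (Instance).** An *instance* is a set of uncolored edges, each directed from a tail to a head, such that no vertex is both a tail and a head. Every head $v$ has $\deg v\le b$ instance edges. Every tail has at least $a\ge\Delta/\lambda$ uncolored edges, counting those outside the instance.

For a head $v$, define
$$b_v=\max(\deg v,\sigma),\qquad s_v=(\Delta/b_v)^{1/30},\qquad \mu_v=4b_vs_v^3 .$$
Let $\beta_v=b_v/4$ in a coarse setting and $\beta_v=\max(\sigma,1)/2$ in an exact one. We always have $s_v\ge\lambda^{100}$, $\beta_v\ge b_v/(2\lambda)$ and $\ln(\Delta/\xi)=O(\sqrt\lambda)$. In a coarse setting, also $\omega\le\sigma/\rho$ and $s_v\le\varepsilon^{-1/60}$.

## 3 How can two endpoints make a random-looking choice?

### 3.1 Cut and choose

**Lemma 5 (I cut, you choose).** *Let each edge of an oriented graph have a multiset of $M$ outcomes. Each vertex has an arbitrary function $f^{\rm in}$ of the outcomes of its incoming edges. It also has a function $f^{\rm out}$ of the outcomes of its $d$ outgoing edges, which changes by at most $1$ when one outcome changes.*

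*Let $Q\le M$ exceed a large constant. In $O(1+\log^*M-\log^*Q)$ rounds, every multiset can be replaced by a multiset of $Q$ of its outcomes, with the following guarantee. For independent uniform outcomes, $\mathbb Ef^{\rm in}$ does not increase, and $\mathbb Ef^{\rm out}$ increases by $O(dQ^{-1/4})$.*

*Proof.* We reduce $M$ to $M'=\max(Q,\ln^2M)$ and repeat. For each outgoing edge, the tail draws $M'$ independent random permutations of the outcomes. The $j$-th *group* consists of their $j$-th entries.

Fix one group per outgoing edge. These groups contain $dM'$ independent uniform entries, and each entry affects the new value of $\mathbb Ef^{\rm out}$ by at most $1/M'$. By McDiarmid's inequality, this value exceeds the old one by $d\sqrt{\ln M/M'}$ with probability at most $M^{-2d}$. Hence some permutations work for all $M^d$ choices of groups, and the tail sends these.

The groups of an edge cover its outcomes evenly. So the head can choose one group per incoming edge without increasing $\mathbb Ef^{\rm in}$. The loss for the tail is at most $d(M')^{-1/4}$, and these losses sum to $O(dQ^{-1/4})$. ∎

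### 3.2 Regions and samples

Consider a coarse setting and a distance-2 vertex coloring with $O(\Delta^4)$ colors. Put $\delta=\sigma/(100b)$ and $(d_0,d_1,d_2)=(\delta,\frac12,\frac12-\delta)$. A partition of $\mathcal P$ into *regions* $R^0,R^1,R^2$ is *fair to $X$* if $\big||X\cap R^i|-d_i|X|\big|\le\omega$ for each $i$.

**Lemma 6 (Regions).** *Every vertex can be given $\varepsilon^{-3}$ partitions, depending only on its color, such that the following holds for every $X\subseteq\mathcal P$. Each vertex has a partition that is fair to $X$. Moreover, at most $\omega$ neighbors of any vertex have a partition that is not.*

*Proof.* Draw all partitions independently, placing each color in $R^i$ with probability $d_i$. By Hoeffding's inequality, a partition is unfair to $X$ with probability at most $e^{-\varepsilon^2\Delta/2}$. All partitions of a given vertex color are unfair with probability at most $e^{-\Delta/(2\varepsilon)}$. More than $\omega$ vertex colors have an unfair partition with probability at most $(\Delta^5e^{-\varepsilon^2\Delta/2})^{\omega}$. Both bounds are $o(2^{-P}\Delta^{-5})$, so a union bound applies. The neighbors of a vertex have distinct colors. ∎

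For a multiset $J_e$ of colors, called the *sample* of $e$, write $m_e(X)=P\,|J_e\cap X|/|J_e|$. We call this the *measure* of $X$.

**Lemma 7 (Samples).** *In $O(\log^*\Delta)$ rounds, all edges obtain samples of size $\varepsilon^{-40}$ such that $m_e(c)\le\omega$ for every color $c$, and for every vertex $w$ and every $X\subseteq\mathcal P$,*
$$\sum_{e\ni w}\max_R\big|m_e(X\cap R)-|X\cap R|\big|\le\varepsilon\omega^2. \tag{1}$$
*Here $R$ ranges over $\mathcal P$ and the regions of all partitions of the endpoints of $e$.*

*Proof.* Let an outcome be a subset of $\mathcal P$ of size $Q=\varepsilon^{-20}$. Orient the graph arbitrarily. For the incoming edges of $w$, and separately for its outgoing edges, let $f$ be the sum in (1), divided by $P$ and maximized over $X$. Each term lies in $[0,1]$.

For fixed $X$, Hoeffding's inequality shows that a term exceeds $\varepsilon^4$ with probability at most $\exp(-\varepsilon^{-11})$. By a union bound, the probability that some $X$ has $\varepsilon^4\Delta$ such terms is below $\varepsilon^4$. Hence $\mathbb Ef\le3\varepsilon^4\Delta$.

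Apply Lemma 5, and let $J_e$ be the multiset union of the $Q$ surviving subsets. By convexity, the left side of (1) is at most $P(6\varepsilon^4+O(\varepsilon^5))\Delta\le\varepsilon\omega^2$. Finally, $m_e(c)\le P/Q\le\omega$. ∎

In an exact setting, we take $J_e=\mathcal P$ and the single region $R^1=\mathcal P$ with $d_1=1$. In both kinds of settings, $\ln|J_e|=O(\sqrt\lambda)$.

An edge is *typical for $X$* if its term in (1) is at most $\omega$. For every $X$, each vertex has at most $\omega$ atypical edges.

### 3.3 Offers

**Lemma 8 (Offers).** *Let each edge $e$ have a set $C_e$ of candidate colors. Let each head have a number $s$ and a bound $y\ge\omega$ on its number of edges, with $m_e(C_e)\ge4s^2y$ for all of them.*

*In $O(1)$ rounds, each head gives pairwise disjoint sets of at most $s$ candidates, called offers, to all but $\omega$ of its edges. For every tail and every $X\subseteq\mathcal P$, at most $|X|/\lambda^3+\omega$ of its edges have both an offer inside $X$ and*
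$$m_e(C_e\setminus X)\ge(\lambda^4/s)\,m_e(C_e).$$

*Proof.* The tail cuts the multiset $J_e\cap C_e$ into groups of size $s$, using random permutations as in Lemma 5. A violation consists of $h\ge\max(1,\omega)$ edges, one group for each, and a set $X$ with $|X|\le\lambda^3h$. There are $\exp(O(\lambda^{3.5})h)$ choices, and each occurs with probability at most $e^{-\lambda^4h}$. Thus some cut has no violation.

The head processes its edges in order. If at least half of the groups of $e$ avoid all earlier offers, it offers one of these groups. Otherwise $e$ gets no offer.

Let $W$ be the final union of the offers. Every element of $J_e\cap C_e$ occurs $s$ times in the groups. So an edge without an offer has $m_e(W)>m_e(C_e)/(2s)\ge2sy\ge|W|+\omega$, and is atypical for $W$. ∎

**Lemma 9 (Sparse offers).** *In Lemma 8, suppose that $s=\lambda^{10}$, $y=b_v$ and $m_e(C_e)\ge\Delta/(2\lambda)$. Let each edge at $v$ have a set $Z_e$ with $m_e(Z_e)\le2\mu_v$. Then $v$ can ensure that the union $\Gamma$ of its offers satisfies $m_e(\Gamma\cap Z_e)\le\beta_v/4$ for all but $O(\omega)$ edges.*

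*Proof.* Let $X^+$ be the set of colors $c$ with $\sum_em_e(c)>2b_v$. By (1), $|X^+|\le\omega$. So edges typical for $X^+$ have $m_e(X^+)\le2\omega\le\beta_v/8$.

Let $v$ choose uniformly among the admissible groups. Given the past, $e$ is offered $c$ with probability at most $2s\,m_e(c)/m_e(C_e)$. Hence $m_e(\Gamma\cap Z_e\setminus X^+)$ is a sum of increments whose conditional means total at most
$$\frac{8\lambda^{11}b_v}{\Delta}\cdot2\mu_v\le b_v\rho^{-0.8}=o(\beta_v).$$
Each increment is at most $\zeta=s\max_cm_e(c)$. By the martingale Chernoff bound, the sum reaches $\beta_v/8$ with probability at most $2^{-\beta_v/(8\zeta)}$.

In a coarse setting this probability is at most $\varepsilon$. In an exact setting with $\beta_v\ge\lambda^{11}$ it is below $1/\Delta$. Otherwise $b\le2\lambda^{12}$, and the expected overlap summed over all edges is at most $b^2\rho^{-0.8}<1$. In each case a suitable outcome exists. ∎

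### 3.4 Demands

The next lemma is the core of the algorithm.

**Lemma 10 (Demands).** *Let some instance edges be called critical, and assume the following.*

- *Each head $v$ of a critical edge has a number $t\in[\beta_v,b_v]$, a color set $\Gamma$, and at most $2t$ critical edges. Put $\kappa=s_v^4$.*
- *Each critical edge $e$ has a color set $Z_e$ with $m_e(Z_e)\le\kappa t$ and $m_e(Z_e\cap\Gamma)\le t/4$.*
- *Each tail of a critical edge has at least $\Delta/(10\lambda)$ critical edges. It has an integer $g\ge0$, with $g\le b_vs_v^3$ for all their heads $v$. For every $X$ with $|X|\le g$, all but $O(\omega)$ of these edges satisfy*
$$m_e(Z_e\setminus X)\ge t+\xi+(g-|X|)/3. \tag{2}$$

*Then in $O(1)$ rounds, some critical edges obtain nonempty demands $A_e\subseteq Z_e$ with two properties.*

- **(T)** *At each such tail, every set of at most $g$ colors is disjoint from some demand.*
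- **(H)** *At each head, any $h>\omega$ demands together contain more than $t$ colors if $h\ge t/2$, and more than $h$ colors outside $\Gamma$ if $h<t/2$.*

We first define random menus. Fix a critical edge and drop the index $e$. Put $p=\lambda^{-3}\kappa^{-2}$. The *rates* are $0$ and the numbers $(1+\frac1{100\lambda})^j/(100\kappa t)$ for $j\ge0$, up to the first that exceeds $\lambda/\xi$. There are $O(\lambda^{3/2})$ rates. For a rate $\theta$, consider the power series
$$\frac{p\,e^{-\theta t}}{t^2}\Big(\sum_{c\in Z\setminus\Gamma}m(c)z_c\Big)^2\exp\Big(\theta\sum_{c\in Z}m(c)z_c\Big). \tag{3}$$
Let $\nu_\theta(A)$ be the sum of the coefficients of the monomials whose set of variables is exactly $A$, and let $\nu=\sum_\theta\nu_\theta$.

The *menu* contains each set $A$ with $\nu(A)>0$ independently. Its probability is the largest power of two not exceeding $\min(1,\nu(A))$. A menu is thus a uniform choice from a multiset of size $M\le\exp\exp\exp(O(\sqrt\lambda))$.

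**Claim 11 (Menus are safe for heads).** *Give weight $\lambda^h$ to each violation of (H) formed by $h$ sets from the menus of distinct edges. The expected total weight at a head is less than $1$.*

*Proof.* Fix $h>\omega$ edges and a rate $\theta_e$ for each, and put $\Theta=1+\sum\theta_e$. We bound the sum of $\prod\nu_{\theta_e}(A_e)$ over all violations.

If $h\ge t/2$, put $x=t$. Otherwise put $x=h$ and substitute $z_c=1$ for all $c\in\Gamma$, which contributes a factor of at most $e^{(\Theta-1)t/4}$. We must then sum the coefficients of the monomials with at most $x$ variables in the product of the series (3).

Coefficientwise, $w^2\le2h^2e^{w/h}$. So, apart from that factor, the product is dominated by
$$(2ph^2/t^2)^h\,e^{-(\Theta-1)t}\prod_ce^{\varphi_cz_c},\qquad \varphi_c=\sum_{e:\,c\in Z_e}(\theta_e+1/h)\,m_e(c).$$
We have $\sum_c\varphi_c\le\Theta\kappa t$. Applying (1) to $\{c:\varphi_c>\Theta\}$ gives
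$$\sum_c(\varphi_c-\Theta)^+\le(2\lambda/\xi+1/h)\,\varepsilon\omega^2\le2h.$$
Moreover,
$$e^\varphi-1=\frac\varphi\Theta\int_0^\Theta e^{\varphi w/\Theta}dw\le\frac\varphi\Theta\, e^{\Theta+(\varphi-\Theta)^+}.$$
Therefore
$$\sum_{|X|\le x}\prod_{c\in X}(e^{\varphi_c}-1)\le e^{2h}\sum_{j\le x}\frac{(\kappa te^\Theta)^j}{j!}\le e^{2h+\Theta x}\Big(\frac{e\kappa t}x\Big)^x .$$

In both cases, the exponential factors involving $\Theta$ multiply to at most $e^x\le e^{2h}$. So the sum is at most $O(ph^2/t^2)^h(e\kappa t/x)^x$.

There are at most $(2et/h)^h$ choices of the edges. Including them, we get $O(p\kappa)^h$ if $h<t/2$, and $O(p\kappa^2)^h$ if $t/2\le h\le2t$. The choices of rates and the weight $\lambda^h$ turn this into $O(\lambda^{-1/2})^h$. The sum over $h\ge1$ is less than $1$. ∎

**Claim 12 (Menus are useful for tails).** *Fix a tail and a nonempty family $\mathcal U$ of $g$-element color sets. Put $H=\ln|\mathcal U|$ and $r=\max(\xi,H/\lambda^2)$. For all but a tenth of the critical edges, with probability at least $1/2$ the menu contains a set disjoint from at least a fraction $r\sqrt\rho/\Delta$ of $\mathcal U$.*

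*Proof.* Let $Y,Y'$ be independent and uniform in $\mathcal U$. By averaging, all but a tenth of the edges violate (2) with probability at most $\varepsilon\lambda^2$, both for $X=Y$ and for $X=Y\cap Y'$. Fix such an edge. Put $\eta=p/4$, so that $\varepsilon\lambda^2=o(\eta)$.

Let $\mathcal D$ be the uniform distribution on those members of $\mathcal U$ that satisfy (2). They form at least half of $\mathcal U$. Write $T_Y=Z\setminus Y$.

Consider the following experiment. Draw $Y\sim\mathcal D$. Draw two colors independently from $T_Y\setminus\Gamma$, in proportion to $m$. Then let each $c\in T_Y$ arrive as a Poisson process of intensity $m(c)$. Let $A_\theta$ be the set of all colors seen by time $\theta$. Define
$$G_\theta(A)=\sum_{Y'\cap A=\emptyset}\mathcal D(Y')\Big(\frac t{m(T_{Y'}\setminus\Gamma)}\Big)^2e^{-\theta(m(T_{Y'})-t)} .$$
Comparing with (3) gives
$$\Pr[A_\theta=A]=\nu_\theta(A)\,G_\theta(A)/p. \tag{4}$$
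Since $m(T_{Y'}\setminus\Gamma)\ge3t/4$, the value $G_\theta(A)$ is at most twice the $\mathcal D$-mass of the sets disjoint from $A$.

The process $G_\theta:=G_\theta(A_\theta)$ is nonincreasing. Given $Y$, the term of $Y'$ decays in expectation at speed
$$d(Y')=m(Z\setminus(Y\cap Y'))-t\in[\xi,\kappa t].$$
Put $\theta^*=\lambda/r$ and $q=1/(10\theta^*\kappa t)$. The bound on $g$ gives $r\le\kappa t$, so $q<1$. Also $\eta q\ge e^{-O(\sqrt\lambda)}$. We show that $G$ often lies in $[\eta q/4,\eta]$ at one of the rates.

*It starts high.* A pair of initial colors $c,c'$ is drawn with probability $G_0\,m(c)m(c')/t^2$. Hence $\Pr[G_0<\eta]\le\eta\kappa^2<1/10$.

*It ends low.* We have $\mathbb EG_{\theta^*}\le2\,\mathbb Ee^{-\theta^*d(Y')}$ for independent $Y,Y'\sim\mathcal D$. If $r=\xi$, this is at most $2e^{-\lambda}$. Otherwise $H>\lambda^2/2$, and at most $(eP/r)^{2r}\le e^{H/\lambda}$ sets $Y'$ have $|Y\setminus Y'|\le r$. For the other sets, (2) for $Y\cap Y'$ gives $d(Y')\ge r/3$ whenever it holds. So
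$$\mathbb EG_{\theta^*}=O(e^{-H/2}+e^{-\lambda/3}+\varepsilon\lambda^2)=o(\eta).$$
In both cases $\Pr[G_{\theta^*}>\eta]<1/10$.

*It makes no large jump.* Given the arrivals so far, the conditional probability of $Y=Y'$ is proportional to the term of $Y'$. Let $q_c$ be the conditional probability of $c\notin Y$. A new color $c$ arrives with intensity $m(c)q_c$ and multiplies $G$ by $q_c$. So a jump with $q_c<q$ occurs by time $\theta^*$ with probability at most $\theta^*\kappa tq=1/10$.

Let $\tau$ be the first time at which $G\le\eta$. We have shown that $\tau\le\theta^*$ and $G_\tau\ge\eta q$ with probability at least $7/10$.

*It survives until the next rate.* Call $Y'$ *far* at a rate $\theta$ if $d(Y')\theta>\lambda$. The far terms have expected sum at most $2e^{-\lambda}$. So with probability $1-o(1)$, they sum to at most $e^{-\lambda/2}=o(\eta q)$ at every rate.

Let $\theta^-\le\tau<\theta^+$ be consecutive rates. The terms that are not far at $\theta^-$ then make up at least half of $G_\tau$. Each of them has $d(Y')(\theta^+-\tau)\le1/100$. For $\theta^-=0$, this follows from $d(Y')\le\kappa t$. Condition on $Y$ and the history up to $\tau$. By Markov's inequality, at least half of their sum remains at time $\theta^+$ with probability at least $0.98$.

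Thus, with probability at least $1/2$, some rate $\theta$ has $G_\theta\in[\eta q/4,\eta]$. By (4), the sets $A$ with $G_\theta(A)\ge\eta q/4$ for some rate have total $\nu$-weight at least $p/(2\eta)=2$. The menu contains one of them with probability at least $1-1/e$. Such a set is disjoint from a fraction of $\mathcal U$ that is at least
$$\frac{\eta q}{16}=\frac r{640\lambda^4\kappa^3t}\ge\frac r{b_vs_v^{13}}\ge\frac{r\sqrt\rho}\Delta .\qquad∎$$

*Proof of Lemma 10.* Fix a tail with $N$ critical edges, and delete any set of at most $N/1000$ of them. Let $\mathcal U$ be the family of $g$-sets that meet all demands chosen so far. Repeat the following $N/2$ times, or until $\mathcal U$ is empty. Take an unused, undeleted edge to which Claim 12 applies. Reveal its menu, and demand a set as in the claim if there is one.

Each success decreases $H+\xi$ by at least a fraction $\sqrt\rho/(2\lambda^2\Delta)$, unless it empties $\mathcal U$. Initially $H+\xi\le3\Delta$. Hence $\Delta\lambda^3/\sqrt\rho\le N/8$ successes empty $\mathcal U$. By Hoeffding's inequality, the procedure fails with probability at most $e^{-N/16}$. There are at most $e^{N/100}$ deletion sets, so with probability at least $1/2$ it succeeds for all of them.

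Let $f$ be the least number of edges whose deletion makes (T) unachievable from the menus. Changing one menu changes $f$ by at most $1$, and $\mathbb Ef\ge N/2000$. Apply Lemma 5 with $Q=\lambda$, with $f^{\rm out}=-f$, and with the weight of Claim 11 as $f^{\rm in}$. This takes $O(1)$ rounds and leaves $\lambda$ menus on each edge.

Afterwards still $\mathbb Ef>0$, so the tail can achieve (T) with sets from surviving menus. A violation of (H) by such sets would contribute at least $\lambda^h\lambda^{-h}=1$ to $\mathbb Ef^{\rm in}$. As $\mathbb Ef^{\rm in}<1$, there is none. ∎

## 4 Deterministic $(2\Delta-1)$-edge coloring algorithm

### 4.1 High level overview of one step

**Lemma 13 (Step).** *Given an instance, regions and samples, the coloring can be extended in $O(1)$ rounds, without using $\Psi$, so that every instance edge is colored, postponed or set aside. Moreover:*

1. *Each head has at most $\sigma$ postponed edges. Each tail has either none or at least $a/100$.*
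2. *Each edge set aside is charged to one endpoint, and each vertex is charged $O(\omega)$ edges.*

*In an exact setting nothing is set aside, and nothing is postponed if $\sigma\le1$.*

The step has four phases.

- **Phase 1** tentatively colors almost all edges of each tail.
- **Phase 2** finishes the tails that have room to spare. The others release most of their tentative colors.
- **Phase 3** places demands on released edges.
- **Phase 4** assigns fallback colors, answers the demands and completes the coloring.

**Setting edges aside.** An edge that is set aside becomes uncolored and takes no further part in the step. Whenever we need an edge to be typical for a set known to its head, the head sets aside the participating edges that are not. It does the same with the exceptional edges of Lemmas 8 and 9. Edges with too few candidates for these lemmas are set aside by their tail. All of this happens $O(1)$ times, with $O(\omega)$ edges per vertex each time.

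**The basic estimate.** At the start, a head $v$ has at least $\Delta-1+\deg v$ free colors. It selects a partition that is fair to this set. Let $R$ be a union of its regions, of total density $d$. Let $y_R$ be the number of colors of $R$ that are in use at $v$ and were assigned in this step.

Apply typicality to $F(v)\cap R$ at the head, and apply typicality and Lemma 6 to $X$ at the tail. For every $X$, all but $O(\omega)$ edges of a tail then satisfy
$$m_e\big((F(v)\cap R)\setminus X\big)\ge d(\Delta-1+\deg v-|X|)-y_R-O(\omega),\qquad m_e(X\cap R)\le d|X|+O(\omega). \tag{5}$$

**Obstructions.** Suppose that each edge of a tail has a set of allowed colors containing its offer. An *obstruction* is an edge set $B$ together with a color set $X$ that contains all allowed colors of $B$ and satisfies $|B|-|X|>C\omega$. Here $C$ is a large constant.

If there is no obstruction, Hall's theorem lets the tail give distinct allowed colors to all but $C\omega$ edges. If there is one, call an edge of $B$ *trapped* if it satisfies the instances of (5) under consideration and
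$$m_e(C_e\setminus X)<(\lambda^4/s)\,m_e(C_e).$$
By Lemma 8, all but $|X|/\lambda^3+O(\omega)$ edges of $B$ are trapped. In particular, at least one is.

### 4.2 Phase 1: Compute a baseline coloring

A *pass* treats a set of edges using a region $R$ of density $d$. It applies Lemma 8 with $C_e=(F(u)\cap F(v)\cap R)\setminus\Psi$ for $e=uv$. Each tail then colors a maximum matching between its edges and the offered colors. If $u$ has $\ell$ uncolored edges, (5) gives
$$m_e(C_e\setminus X)\ge d(\ell-|X|-|\Psi|)-y_R-O(\omega),\qquad m_e(C_e\cap X)\le d|X|+O(\omega). \tag{6}$$
In each pass below, (6) with $X=\emptyset$ verifies the hypothesis of Lemma 8 for all but $O(\omega)$ edges per tail.

**Dropped edges.** In a coarse setting, each head *drops* $\min(\sigma,\deg v)$ of its edges. A tail with at least $a/100$ dropped edges postpones them. All other dropped edges take part in a pass in $R^0$, with $s=\lambda^{10}$ and $y=\sigma$.

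An obstruction would have $|X|\le\ell/100$. By (6), at least half of the measure of $C_e$ lies outside $X$, so no edge could be trapped. Thus all but $O(\omega)$ of these edges are colored, permanently, and the rest are set aside. In an exact setting, no edge is dropped.

Each tail $u$ sorts its other instance edges by $b_v$ and splits them into an *upper* and a *lower* half, rounding the upper half down. Let $b_u$ be the largest value of $b_v$ in the lower half, and let $s_u=(\Delta/b_u)^{1/30}$.

**Upper edges.** These take part in a pass in $R^1$, with $s=\lambda^{10}$ and $y=b$. Now $|X|\le\ell/2$, so (6) leaves at least a sixth of the measure outside $X$. Again there is no obstruction, and the $O(\omega)$ unmatched edges are set aside.

**Lower edges.** We run $60$ passes in $R^1$, with $s=s_v$ and $y=b_v$. A tail participates as long as it has $x>b_us_u^3$ uncolored lower edges that are not set aside. Note that $s_v\ge s_u$ and $b_vs_v^2\le b_us_u^2$.

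Suppose that $x/\sqrt{s_u}$ edges remain unmatched in a pass. By Hall's theorem, there is an obstruction with $|X|\le x-x/\sqrt{s_u}$. By (6), a fraction of at least $1/(7\sqrt{s_u})\ge\lambda^4/s_v$ of the measure of $C_e$ lies outside $X$. So no edge is trapped, a contradiction. Since $s_u^{30}=\Delta/b_u$, at most $b_us_u^3$ lower edges remain at the end.

### 4.3 Phase 2: Offer options and release a pool

Upper and lower edges that are not set aside are *active*. Their tentative colors are their *baseline* colors. At the end of Phase 1, fix the following for each tail $u$.

- $\ell\ge0.99a$ is the number of its active or uncolored edges.
- $U$ is the set of colors on its other edges, so $|U|\le\Delta-\ell$.
- $S$ is the set of its baseline colors.

At the same time, fix $C_e=F(v)\setminus(U\cup\Psi)$ and $Z'_e=C_e\setminus S$. Put $D=\Delta/\lambda^2$. The quantities $b\lambda^{10}$, $b_us_u^3$, $\sigma$, $\omega$ and $\Delta/\lambda^3$ are all $o(D)$. By (5), for every $X$, all but $O(\omega)$ active edges satisfy
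$$m_e(C_e\setminus X)\ge\ell-|X|-o(D). \tag{7}$$

Apply Lemmas 8 and 9 to the active edges, with $s=\lambda^{10}$. In Lemma 9, use the set $Z'_e$ if $m_e(Z'_e)\le2\mu_v$, and the empty set otherwise. We call the offered colors *options*, and write $\Gamma_v$ for their union at $v$.

Allow each active edge its baseline color and its options. At a head, these sets are pairwise disjoint. A tail without an obstruction colors all but $O(\omega)$ active edges permanently, sets the rest aside, and is finished. All other tails are *tight*.

**Lemma 14.** *At a tight tail, $\ell-o(D)$ edges are active. Every $Z\subseteq S$ with $|Z|\ge D$ satisfies $m_e(C_e\cap Z)\ge D/2$ for all but $o(D)$ active edges.*

*Proof.* Let $(B,X)$ be an obstruction. A trapped edge has $m_e(C_e\setminus X)=o(D)$. So (7) gives $|B|>|X|\ge\ell-o(D)$.

All but $o(D)$ edges of $B$ have distinct baseline colors in $X$, so $|X\setminus S|=o(D)$. Hence all but $o(D)$ active edges have $m_e(C_e\setminus S)=o(D)$. Those that are also typical for $S\setminus Z$ and satisfy (7) for the empty set have
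$$m_e(C_e\cap Z)\ge m_e(C_e)-m_e(C_e\setminus S)-m_e(S\setminus Z)\ge|Z|-o(D).\qquad∎$$

Applying Lemma 8 to $\mathcal P\setminus Z$, we see that such a set $Z$ meets the options of all but $o(D)$ active edges.

A tight tail splits its active lower edges into two sets $L_1,L_2$, each of size at least $\ell/5$. It then selects a largest set $K$ of at most $2D$ baseline colors of active edges with the following property: among the edges of $L_2$ whose baseline color is not in $K$, at most $|K|$ have an option in $K$. By the preceding paragraph, $|K|<D$.

The edges with baseline color in $K$ keep it permanently. All other active edges become uncolored and form the *pool* $\Pi$. Let $O$ be the set of their baseline colors. By the maximality of $K$ and Hall's theorem:

> (∗) Any set of at most $D$ colors of $O$ can be matched, as options, to distinct edges of $L_2\cap\Pi$.

Put $g=|\Pi|-|O|-1$. Since the tail is tight, some pool edge had no baseline color, so $0\le g<b_us_u^3$. The set $\Pi$ stays fixed from now on. A pool edge that is later postponed or set aside is called *lost*.

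### 4.4 Phase 3: Place the demands

Let $b'$ be the number of pool edges at a head $v$.

- In a coarse setting, put $t=\max(b',b_v/4)$.
- In an exact setting, call $v$ *idle* if $b'<\sigma$, and otherwise put $t=b'-1/2$. A tail with at least $a/100$ pool edges at idle heads postpones those edges.

If $m_e(Z'_e)>2\mu_v$, let $Z_e$ be a subset of $Z'_e\setminus\Gamma_v$ of measure between $\mu_v$ and $2\mu_v$. It exists because $m_e(\Gamma_v)\le\lambda^{10}b_v+\omega\le\mu_v$. Otherwise let $Z_e=F(v)\setminus(U\cup S\cup\Psi)$, with the current set $F(v)$.

At a tail that has lost at most $D$ edges, the remaining upper pool edges at non-idle heads are *critical*. Other tails have no critical edges.

**Lemma 15.** *The critical edges satisfy the hypotheses of Lemma 10 with $\Gamma=\Gamma_v$.*

*Proof.* We have $t\in[\beta_v,b_v]$ and $b'\le2t$. A tail with critical edges has at least $\ell/2-O(D)-a/100\ge\Delta/(10\lambda)$ of them. They are upper edges, so $g<b_us_u^3\le b_vs_v^3$.

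In the first case of the definition of $Z_e$, all bounds are immediate, since typical edges have $m_e(Z_e\setminus X)\ge\mu_v-|X|-\omega$.

Consider the second case. Since Phase 1, the set $F(v)$ has lost only options and gained only baseline colors, which are not options. So $m_e(Z_e)\le2\mu_v+b_v+\omega\le\kappa t$. Also $m_e(Z_e\cap\Gamma_v)\le\beta_v/4\le t/4$, by Lemma 9.

It remains to prove (2). Let $|X|\le g$ and $x=g-|X|$. At least $g+1$ edges of the tail were uncolored after Phase 1, so
$$|U\cup S\cup X|\le\Delta-1-x.$$
In an exact setting, $|F(v)|\ge\Delta-1+b'$. Hence $|Z_e\setminus X|\ge b'+x=t+\xi+x$.

In a coarse setting, $v$ has dropped $\sigma$ edges and $b_v=\deg v$. For $R=R^1\cup R^2$ we have $y_R\le b_v-\sigma-b'$, so (5) gives
$$m_e(Z_e\setminus X)\ge(1-\delta)(b_v+x-|\Psi|)-(b_v-\sigma-b')-O(\omega)\ge b'+\sigma/2+x/2.$$
Phase 1 used no color of $R^2$, and $Z_e\supseteq Z'_e\setminus\Gamma_v$. So (5) for $R^2$ at the end of Phase 1, together with Lemma 9, gives
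$$m_e(Z_e\setminus X)\ge0.49(b_v+x-|\Psi|)-b_v/16-O(\omega)\ge b_v/4+\xi+x/3.$$
These two bounds imply (2). ∎

We apply Lemma 10 and obtain the demands.

### 4.5 Phase 4: Complete the coloring

**Fallback offers.** Each head $v$ computes a maximum matching between its demands and their colors outside $\Gamma_v$. Let $\Lambda_v$ be the set of matched colors. We apply Lemma 8 with $s=\lambda^{10}$ and $y=b_v$ to all pool edges that are not lost, with candidates
$$C'_e=C_e\setminus(\Gamma_v\cup\Lambda_v\cup K).$$
We have $m_e(\Gamma_v\cup\Lambda_v)=o(D)$ and $|\Pi|\le\ell-|K|$. So (7) gives, with $O(\omega)$ exceptions for each $X$,
$$m_e(C'_e\setminus X)\ge|\Pi|-|X|-o(D). \tag{8}$$
By Lemmas 14 and 8, every $Z\subseteq O$ with $|Z|\ge D$ meets all but $o(D)$ of the tail's fallback offers.

**Fixing options.** Consider a tail that has lost at most $D$ edges. It selects a largest set $\Phi\subseteq O$ of at most $2D$ colors that meets the fallback offers of at most $|\Phi|$ edges of $L_1$. By the preceding paragraph, $|\Phi|<D$. Using (∗), the tail *fixes* the colors of $\Phi$ as options on distinct edges of $L_2\cap\Pi$.

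By the maximality of $\Phi$, every $Z\subseteq O\setminus\Phi$ with $|Z|\le D$ meets the fallback offers of at least $|Z|$ edges of $L_1$. Hence:

> (∗∗) For every $Z\subseteq O$ with $|Z|\le D$, at least $|Z|$ lower pool edges have a fallback color or a fixed option in $Z$.

**Answering the demands.** Let $W\subseteq\Gamma_v$ be the set of options fixed at $v$. We claim that all but $\omega$ demands can be matched to distinct colors outside $W$.

Otherwise, some $h>\omega$ demands contain fewer than $h$ colors outside $W$. If $h<t/2$, this contradicts (H) directly. If $h\ge t/2$, note that $h+|W|\le b'$, because demands lie on upper edges and fixed options on lower edges. The demands then contain at most $b'-1\le t$ colors, again contradicting (H).

The color sets that can be matched to distinct demands form a matroid. In it, $\Lambda_v$ spans all colors outside $\Gamma_v$. So an equally large matching exists within $(\Gamma_v\cup\Lambda_v)\setminus W$. The head uses it as its *answers*, and sets aside the edges whose demand is unanswered.

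Each remaining pool edge is now allowed its fallback colors, its fixed option and its answer, as far as it has them. These colors are free at both endpoints. At every head, the allowed sets are pairwise disjoint.

**Lemma 16.** *No tail has an obstruction.*

*Proof.* Let $(B,X)$ be one. A trapped edge and (8) give $|B|>|X|\ge|\Pi|-o(D)$. So $|\Pi\setminus B|<D$. In particular, the tail lost fewer than $D$ edges, and both (T) and (∗∗) hold.

Let $n_{\rm low}$ and $n_{\rm up}$ count the lower and upper edges of $\Pi\setminus B$. An edge with a fallback color or fixed option outside $X$ is not in $B$. Apply (∗∗) to a subset of $O\setminus X$ of size $\min(|O\setminus X|,D)$. As $n_{\rm low}<D$, we get $|O\setminus X|\le n_{\rm low}$.

Let $Y$ consist of $X\setminus O$ and one color from each demand on an edge outside $B$. A demand on an edge of $B$ has its answer in $X\setminus O$. So $Y$ meets every demand. But
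$$|Y|\le|X|-|O|+n_{\rm low}+n_{\rm up}\le(|B|-1)-|O|+(|\Pi|-|B|)=g,$$
which contradicts (T). ∎

Each tail therefore colors all but $O(\omega)$ of its remaining pool edges and sets the rest aside. Edges were postponed only in Phase 1 of a coarse setting and in Phase 3 of an exact one, both in accordance with item 1. This proves Lemma 13. ∎

### 4.6 Proof of Theorem 1

For bounded $\Delta$, use Theorem 17. Otherwise attach virtual leaves so that every original vertex has degree $\Delta$.

**Parameters.** Let $\gamma=10^5$, $x_0=\Delta^{1/(200\gamma)}$ and $x_{j+1}=(\ln x_j)^\gamma$. Stop at the first $x_J$ below a sufficiently large constant. Let $\rho_1<\dots<\rho_z$ be the sequence
$$x_J,\ x_J^\gamma,\ x_{J-1},\ x_{J-1}^\gamma,\ \dots,\ x_0,\ x_0^\gamma .$$
Then $\rho_1$ lies between two large constants, $z=O(\log^*\Delta)$, and
$$\rho_{k+1}\ge\rho_k^\gamma,\qquad 2\ln\rho_{k+2}\le\rho_k^{1/6000},\qquad\rho_z=\Delta^{1/200}.$$
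Put
$$b_k=\Delta/\rho_k,\qquad a_k=\Delta/\rho_k^{1/3000},\qquad\sigma_k=\Delta/\rho_{k+1}^2,\qquad\varepsilon_k=\rho_{k+2}^{-2},\qquad\Psi_k=[\sigma_k/100].$$
For $k\le z-2$, these define a coarse setting, which we call *level $k$*.

**Preprocessing.** We compute a distance-2 coloring, and then the regions and samples of all levels in parallel. We also compute an auxiliary $O(\Delta)$-edge coloring by Lemma 20.

Next, give each pair of vertices a weight equal to its number of common neighbors, plus $\Delta$ if the pair is adjacent. The total weight at a vertex is at most $2\Delta^2$. Theorem 18, with relative defect $1/(4\rho_1^2)$, partitions the vertices into $O(\rho_1^4)=O(1)$ *classes*. All of this takes $O(\log^* n)$ rounds.

Call an edge $uv$ *usable by $u$* if $u$ is an original vertex, $v$ lies in another class, and $v$ has at most $b_1$ neighbors in the class of $u$. The weight from $u$ to its own class is at most $\Delta^2/(2\rho_1^2)$. Each unusable edge accounts for at least $b_1/2$ of it. So all but $2b_1$ edges of an original vertex are usable by it.

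The edges usable by neither endpoint thus have maximum degree at most $2b_1$. By Lemma 20, we color them with $O(b_1\log\rho_1)\le\Delta$ colors outside $\Psi_1$. Every other edge joins two different classes.

**The levels.** For $k\ge2$, we build a set $E_k$ of directed uncolored edges. In it, all in-degrees are at most $b_k$ and all positive out-degrees are at least $a_k$. At each level, we go through the classes and apply Lemma 13 once per class, with $a=a_k$.

At level $1$, the vertices of the current class are the tails. Their instance consists of all edges usable by them that have not been postponed or set aside. Any such edge that already has a color is first uncolored. Each tail then has at least $\Delta/2$ uncolored edges. At level $k\ge2$, the instance consists of the edges of $E_k$ whose tail is in the current class.

After level $k$, we distribute the leftover edges as follows.

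- Postponed edges join $E_{k+1}$. Their in-degrees are $O(\rho_1^4\sigma_k)\le b_{k+1}/2$, and their positive out-degrees are at least $a_k/100\ge a_{k+1}$.
- Each edge set aside is directed toward the endpoint charged for it. The in-degrees are $O(\rho_1^4\varepsilon_k\Delta)\le b_{k+2}/2$. If a vertex has at least $a_{k+2}$ such outgoing edges, they join $E_{k+2}$.
- The other edges set aside have maximum degree at most $2a_{k+2}$. Lemma 20 colors them in $O(1)$ rounds with $O(a_{k+2}\log\rho_{k+2})\le\sigma_k/200$ colors. We take these from $\Psi_k\setminus\Psi_{k+1}$, which has not been used so far.

This maintains the degree conditions on the sets $E_k$. Each level takes $O(1)$ rounds.

**Finishing.** After level $z-2$, only $E_{z-1}$ and $E_z$ remain. For both, $\rho=\Delta^{\Omega(1)}$, so exact settings apply. We treat each of the two sets, class by class, by applying Lemma 13 repeatedly to the postponed edges.

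An application replaces $b$ by $b/\lambda$ and $a$ by $a/100$. It increases $\lambda$ by a factor greater than $100$, so the condition $a\ge\Delta/\lambda$ persists. As $\lambda=\Delta^{\Omega(1)}$, we reach $\sigma\le1$ after $O(1)$ applications, and then all edges are colored.

The total running time is $O(\log^* n)+O(z)=O(\log^* n)$. ∎

Corollary 2 follows from Theorems 1 and 19.

## A Complementary subroutines

**Theorem 17 ([Lin92, PR01]).** *An $O(\Delta^2)$-edge coloring and a distance-2 vertex coloring with $O(\Delta^4)$ colors can be computed deterministically in $O(\log^* n)$ rounds. A $(2\Delta-1)$-edge coloring can be computed deterministically in $O(\Delta+\log^* n)$ rounds.*

**Theorem 18 ([KS18, Theorem 2], building on [Kuh09]).** *For every constant $\alpha\in(0,1/e)$, a graph with positive edge weights can be vertex colored with $O(\alpha^{-2})$ colors, deterministically in $O(\log^* n)$ rounds, so that at every vertex the monochromatic edges carry at most an $\alpha$-fraction of the incident weight.*

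**Theorem 19 ([JMS25]).** *Suppose that $(2\Delta-1)$-edge coloring takes $T(n,\Delta)$ rounds. For $\Delta\ge3$, a $(2\Delta-2)$-edge coloring can then be computed in $O(\log n)+T(n,\Delta-1)$ deterministic rounds. For randomized algorithms, the same holds with $O(\log\log n)$ in place of $O(\log n)$.*

**Lemma 20 (Palette reduction).** *Given a proper $N$-edge coloring of a graph of maximum degree at most $d\le N/2$, a proper edge coloring with $O(d\log(N/d))$ colors can be computed in one round. In particular, an $O(\Delta)$-edge coloring can be computed in $O(\log^* n)$ rounds.*

*Proof.* Let $k=3\lceil\log_2(N/d)\rceil$. Give every old color a list of $k$ independent random elements of $[512kd]$. The probability that some $h\le d$ lists contain fewer than $2kh/3$ distinct elements is at most
$$\sum_{h\le d}\Big(\frac{eN}h\Big)^h2^{kh}\Big(\frac h{512d}\Big)^{kh/3}\le\sum_{h\ge1}\big(e\,4^{-k}N/d\big)^h<1.$$
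Fix lists for which this does not happen.

By Hall's theorem, each vertex can select $2k/3$ elements from the list of each incident edge so that its selections are pairwise disjoint. The two selections for an edge intersect, and the edge takes a common element.

For the last statement, start from Theorem 17 and iterate $O(\log^*\Delta)$ times. ∎
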